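# On Coalescing Brownian Particles in Higher Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the modified massive Arratia flow to closed Riemannian manifolds of any dimension $d$. Brownian particles with diffusion rates inversely proportional to their masses are paired by an optimal matching. Partners at distance $r$ attract each other with force $\theta/(2r)$, and particles merge on contact. We prove that this system can be started from every probability measure if and only if $\theta>d-2$. It then solves a corrected Dean–Kawasaki equation and comes down from infinity at the sharp rate $t^{-d/(d+2)}$. For $d\ge2$ and every non-atomic initial measure, it satisfies Schilder's theorem for the Wasserstein action.

## 1 Introduction

The Arratia flow [2] consists of Brownian particles that start from all points of the line and stick together when they meet. In Konarovskyi's *modified massive Arratia flow* (MMAF) [11], each particle carries a mass, masses add up at collisions, and the diffusion rate is the reciprocal of the mass. Started from the uniform distribution, the MMAF has of order $t^{-1/3}$ particles at time $t$ [12]. Its mass distribution solves a corrected Dean–Kawasaki equation, and its short-time large deviations are governed by the Wasserstein metric [15]. The uncorrected equation, in contrast, is solved only by finitely many particles of equal mass [13]. The MMAF is therefore regarded as a Brownian motion on the Wasserstein space. Konarovskyi and Marx [14] supported this view by obtaining it from a cylindrical Wiener process conditioned to coalesce.

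This theory is one-dimensional, as are the diffusions of [16, 18]. In dimension $d\ge2$, independent Brownian particles never meet. Accordingly, the counterpart of the MMAF constructed by Dello Schiavo [4, 5] has no coalescence. It lives on purely atomic measures and its masses are frozen. It satisfies one of the two Varadhan inequalities, while the other fails in general. Sturm [19] constructed a reversible diffusion in every dimension by relaxing a Dirichlet form, and proved that its intrinsic metric is at least the Wasserstein distance.

The goal of this paper is to construct a *coalescing* particle system in every dimension which starts from any measure and has the three properties of the MMAF listed above.

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge1$ with distance $\rho$. Let $\mathcal P$ be the compact space of probability measures on $M$, equipped with the quadratic Wasserstein distance $W_2$. We write $\mu(\varphi)=\int\varphi\,d\mu$ and denote by $N(\mu)$ the number of points in the support of $\mu$. Fix $\theta\ge0$. A finitely supported measure evolves by the following rules.

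- **(S1)** At each time, the atoms are paired by a matching $\sigma$ which depends only on their positions. Partners are at distance $O(N^{-1/d})$, and some atoms may have no partner. The matching is defined in Section 2.
- **(S2)** An atom of mass $m$ performs a Brownian motion with diffusion rate $1/m$. If it has a partner at distance $r$, it also has a drift of size $\theta/(2mr)$ towards the partner.
- **(S3)** Atoms that meet merge, and their masses add up.

These rules determine a unique law $\mathbb P_\nu$ for each finitely supported $\nu$ (Section 3.1).

In flat space, the distance within an isolated pair is a Bessel process of dimension $d-\theta$, up to a constant time change. For $\theta=d-1$ it is a martingale, as in the MMAF. For $\theta=2(d-2)$ and $d\ge3$, the pair consists of two Brownian particles conditioned to meet. For $d=1$ and $\theta=0$, the rules are those of the MMAF on the circle.

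**Definition 1.1.** A continuous $\mathcal P$-valued process $\mu_t$, $t\ge0$, is a *massive coalescing flow* starting at $\mu$ if

- **(E1)** $\mu_0=\mu$;
- **(E2)** for each $s>0$, $N(\mu_s)<\infty$ almost surely;
- **(E3)** for each $s>0$, the conditional law of $\mu_{s+t}$, $t\ge0$, given the past up to time $s$, is $\mathbb P_{\mu_s}$.

We write $N_t=N(\mu_t)$. For a finitely supported $\nu$ and $\varphi\in C^\infty(M)$, set
$$
\Gamma(\nu)\varphi=\frac12\sum_{x\in\operatorname{supp}\nu}\Delta\varphi(x)-\frac\theta2\sum_{\{x,y\}\in\sigma}\frac1{\rho(x,y)}\int_0^{\rho(x,y)}\nabla^2\varphi(\dot\xi_u,\dot\xi_u)\,du, \tag{1.1}
$$
where $\xi$ is the minimizing unit-speed geodesic from $x$ to $y$. The first sum is the correction term of [15].

**Theorem 1.2.** *(i) Let $\mu\in\mathcal P$ have infinite support. A massive coalescing flow starting at $\mu$ exists if and only if $\theta>d-2$.*

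*Let now $\theta>d-2$, and consider any massive coalescing flow starting at any $\mu\in\mathcal P$.*

*(ii) The flow solves $d\mu_t=\Gamma(\mu_t)\,dt+\operatorname{div}(\sqrt{\mu_t}\,dW_t)$. That is, for each $\varphi\in C^\infty(M)$,*
$$
\mu_t(\varphi)-\mu(\varphi)-\int_0^t\Gamma(\mu_s)\varphi\,ds \tag{1.2}
$$
*is a continuous martingale with quadratic variation $\int_0^t\mu_s(|\nabla\varphi|^2)\,ds$.*

*(iii) For $t\le1$ we have $\mathbb E N_t\le Ct^{-d/(d+2)}$, with $C$ independent of $\mu$. If $\mu$ dominates a positive multiple of the volume measure on some ball, then also $\mathbb E N_t\ge c_\mu t^{-d/(d+2)}$ for small $t$, with $c_\mu>0$.*

For $\gamma\in C([0,1],\mathcal P)$, let
$$
I(\gamma)=\frac12\int_0^1|\dot\gamma_t|^2\,dt
$$
if $\gamma_0=\mu$ and $\gamma$ is absolutely continuous with $W_2$-metric derivative $|\dot\gamma_t|$. Otherwise let $I(\gamma)=\infty$.

**Theorem 1.3.** *Let $d\ge2$ and $\theta>d-2$, and let $\mu$ have no atoms. For every massive coalescing flow starting at $\mu$, the processes $(\mu_{\varepsilon t})_{t\in[0,1]}$ satisfy the large deviation principle in $C([0,1],\mathcal P)$ as $\varepsilon\to0$, with speed $1/\varepsilon$ and good rate function $I$.*

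Since $\mathcal P$ is a geodesic space, the contraction principle gives both Varadhan inequalities. For every Borel set $B\subset\mathcal P$,
$$
-\tfrac12W_2(\mu,B^\circ)^2\le\liminf_{t\to0}t\log\mathbb P[\mu_t\in B]\le\limsup_{t\to0}t\log\mathbb P[\mu_t\in B]\le-\tfrac12W_2(\mu,\overline B)^2 .
$$

We do not prove uniqueness in law for general initial measures. For the MMAF this is the main open problem named in [14], and it is not settled here. Theorems 1.2 and 1.3 hold for every flow, so they do not depend on it. The matching rule is a choice, and we do not claim that it is the only possible one.

In dimension one, the number of particles is controlled through their order. We replace this by a variational argument: the drift follows the matching that maximizes a certain gain, and the maximal gain is a Lyapunov function, uniformly in the masses. Several other ingredients are borrowed.

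- Pair terms like the one in (1.1) occur in [18] and in Keller–Segel particle systems [7, 9].
- Coalescing massive particles with an attractive drift were used in [7].
- The Bessel comparison in Section 4.1 follows [9].
- Section 5 follows the scheme of [3, 10].
- Appendix B is a dynamic version of the approximation of transport plans by maps [17].

**Content of the paper.** Section 2 defines the matching. In Section 3 we construct the finite system and estimate its number of particles. Theorems 1.2 and 1.3 are proved in Sections 4 and 5. The appendices contain a continuity result and an approximation lemma.

## 2 On optimal matchings

Fix $p\in(0,1/4]$ and a positive $r_0$ smaller than a third of the injectivity radius. If $\theta>d-2$, we take $p$, and then $r_0$, so small that
$$
\kappa:=\tfrac12(\theta-d+2-p)>0,\qquad \rho(x,y)\,\Delta_x\rho(x,y)\le d-1+\kappa\quad\text{for }0<\rho(x,y)\le r_0. \tag{2.1}
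$$
Fix $K$ such that, for $r\le r_0$, every subset of $M$ with mutual distances at least $r$ has at most $\frac12(K/r)^d$ points. Put
$$
\ell_n=\min(r_0,Kn^{-1/d}),
$$
and let $n_0$ be the first $n$ with $Kn^{-1/d}\le r_0$.

For $y\in M^n$, write $\rho_{ij}=\rho(y_i,y_j)$ and $\operatorname{sep}(y)=\min_{i\ne j}\rho_{ij}$. Let $D_n=\{\operatorname{sep}>0\}$. A *matching* $\sigma$ is a set, possibly empty, of disjoint pairs of indices. Define
$$
F_\sigma(y)=\sum_{\{i,j\}\in\sigma}\Big(1-\big(\rho_{ij}/\ell_n\big)^p\Big),\qquad F(y)=\max_\sigma F_\sigma(y)\in[0,n/2].
$$
The matching in (S1) is the maximizer $\sigma(y)$. If the maximizer is not unique, we call $y$ a *tie* and put $\sigma(y)=\emptyset$.

**Lemma 2.1.** *Let $y\in D_n$ and let $\sigma$ be a maximizer.*

1. *Every pair in $\sigma$ has length at most $\ell_n$. If $n\ge n_0$, at least $n/2$ indices are matched.*
2. *If $\rho_{ij}<\ell_n$ and $\rho_{ij}<\rho_{jk}$ for all $k\ne i,j$, then $i$ is matched.*
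3. *If $\operatorname{sep}(y)<\ell_n$, then $\sigma$ contains a pair of length at most $C_p\operatorname{sep}(y)$.*
4. *The ties form a relatively closed null subset of $D_n$. Off this set, $\sigma(\cdot)$ is locally constant.*

*Proof.* 1. A pair longer than $\ell_n$ can be removed with profit. Two unmatched points closer than $\ell_n$ can be added with profit. So if $n\ge n_0$, at most $\frac12(K/\ell_n)^d=n/2$ points are unmatched.

2. If $i$ were unmatched, we could add $\{i,j\}$, remove the pair containing $j$ if there is one, and increase the gain.

3. Let $\rho_{ij}=\operatorname{sep}(y)=:s$ and suppose $\{i,j\}\notin\sigma$. At least one of $i,j$ is matched. If exactly one is, the exchange above shows that its pair has length at most $s$.

Otherwise $\sigma$ contains $\{i,k\}$ and $\{j,l\}$, with lengths $a\le b$, say. Comparison with $\{i,j\},\{k,l\}$ and concavity give
$$
a^p+b^p\le s^p+(a+b+s)^p\le 2s^p+b^p+pa^p .
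$$
Hence $(1-p)a^p\le2s^p$.

4. Let $\sigma\ne\sigma'$ be maximizers at $y$. By part 1, $F_\sigma$ and $F_{\sigma'}$ are smooth near $y$. If $i$ has partner $j$ in $\sigma$, then
$$
\nabla_iF_\sigma=p\ell_n^{-p}\rho_{ij}^{p-2}\exp_{y_i}^{-1}y_j.
$$
This vector is nonzero and determines $y_j$. Thus $\nabla(F_\sigma-F_{\sigma'})\ne0$, and the ties lie locally in finitely many hypersurfaces. The other claims follow from the continuity of each $F_\sigma$. ∎

**Lemma 2.2.** *Let $y^*\in M^n$, and let $y'\in D_{n'}$ list its distinct entries. Then*
$$
n'-F(y')\le n-F(y^*). \tag{2.2}
$$
*Moreover, there is $C(y^*)$ such that for all $y\in M^n$,*
$$
F(y)\le F(y^*)+C(y^*)\max_i\rho(y_i,y_i^*). \tag{2.3}
$$

*Proof.* From a maximizer at $y^*$, remove the pairs containing one of the $n-n'$ discarded indices. Each of them has gain at most $1$. The gains of the remaining pairs do not decrease, since $\ell_{n'}\ge\ell_n$. This proves (2.2).

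For (2.3), note that $r_*^p-r^p\le r_*^{p-1}|r-r_*|$ if $r_*>0$, and $r_*^p-r^p\le0$ if $r_*=0$. Apply this to every pair. ∎

## 3 Finite particle system

### 3.1 Construction

Let $\nu=\sum_{i=1}^nm_i\delta_{y_i}$ with $m_i>0$ and $y\in D_n$. Consider on $D_n$ the operator
$$
\mathcal L=\sum_{i=1}^n\Big(\frac1{2m_i}\Delta_i+b_i\cdot\nabla_i\Big),
$$
where $b_i=-\frac\theta{2m_i}\nabla_i\log\rho_{ij}$ if $\{i,j\}\in\sigma(y)$, and $b_i=0$ if $i$ is unmatched.

The drift is bounded on each set $\{\operatorname{sep}\ge\varepsilon\}$. By Girsanov's theorem, there is an $\mathcal L$-diffusion $y(t)$, unique in law, up to the time
$$
\zeta=\lim_{\varepsilon\to0}\tau_\varepsilon,\qquad\tau_\varepsilon=\inf\{t:\operatorname{sep}(y(t))\le\varepsilon\}.
$$
For $t>0$, the law of $y(t)$ on $\{t<\zeta\}$ is absolutely continuous. In particular, the process spends zero time at ties.

Put $\mu_t=\sum_im_i\delta_{y_i(t)}$. A pair $\{i,j\}\in\sigma$ of length $r$ contributes
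$$
m_ib_i\cdot\nabla\varphi(y_i)+m_jb_j\cdot\nabla\varphi(y_j)=-\frac\theta{2r}\big[(\varphi\circ\xi)'(r)-(\varphi\circ\xi)'(0)\big] \tag{3.1}
$$
to the drift of $\mu_t(\varphi)$. So Itô's formula gives (1.2) on $[0,\zeta)$, with the stated quadratic variation. By (1.1),
$$
|\Gamma(\nu)\varphi|\le C\,N(\nu)\,\|\nabla^2\varphi\|_\infty. \tag{3.2}
$$

On $\{\zeta<\infty\}$, it follows that $\mu_t$ converges as $t\uparrow\zeta$ to a measure $\mu_\zeta$ with at most $n$ atoms. The set of limit points of $y_i(t)$ is connected and lies in $\operatorname{supp}\mu_\zeta$. Hence $y(t)$ converges to some $y(\zeta)$, and $y(\zeta)\notin D_n$. We restart the construction from $\mu_\zeta$, which has fewer than $n$ atoms.

After at most $n-1$ restarts, this defines a continuous strong Markov process with law $\mathbb P_\nu$. It satisfies (1.2) for all $t$, and $N_t$ is non-increasing.

### 3.2 A Lyapunov function

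*In the rest of this section, $\theta>d-2$.* When the current state has $n$ atoms, set
$$
A=\frac p2\,\ell_n^{-p}\sum_{\{i,j\}\in\sigma}\Big(\frac1{m_i}+\frac1{m_j}\Big)\rho_{ij}^{p-2}.
$$

**Proposition 3.1.** *Let $N(\nu)=n$ and $\beta=\kappa/2$. Then*
$$
\kappa\,\mathbb E_\nu\int_0^{t\wedge\zeta}A_s\,ds\le\mathbb E_\nu F(y(t\wedge\zeta))-F(y(0))\le\frac n2, \tag{3.3}
$$
$$
\mathbb E_\nu\exp\Big(\beta^2\int_0^\infty A_s\,ds\Big)\le e^{\beta(n-F(y(0)))}\le e^{\beta n}. \tag{3.4}
$$

*Proof.* In the definition of $F_\sigma$, replace $\rho$ by a function which is smooth off the diagonal, equals $\rho$ where $\rho\le2r_0$, and exceeds $r_0$ elsewhere. This changes neither $F$ nor the maximizers, and it makes each $F_\sigma(y(t))$ an Itô process on $[0,\zeta)$.

Apply Tanaka's formula repeatedly to the maximum of these finitely many processes. Since no time is spent at ties,
$$
F(y(t))=F(y(0))+\sum_\sigma\int_0^t\mathbb 1_{\{\sigma(y(s))=\sigma\}}\,dF_\sigma(y(s))+L_t ,
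$$
where $L$ is non-decreasing.

The pairs of $\sigma=\sigma(y)$ are disjoint, so particle $i$ enters $F_\sigma$ only through its own pair $\{i,j\}$. By (2.1), its contribution to $\mathcal LF_\sigma$ is
$$
\frac{p\,\ell_n^{-p}\rho_{ij}^{p-2}}{2m_i}\big(1-p-\rho_{ij}\Delta_i\rho_{ij}+\theta\big)\ge\kappa\,\frac{p\,\ell_n^{-p}\rho_{ij}^{p-2}}{2m_i}.
$$
Thus $\mathcal LF_\sigma\ge\kappa A$, and (3.3) follows by localization.

Since $\rho_{ij}\le\ell_n$, the quadratic variation of $F(y(t))$ grows at the rate
$$
\sum_{\{i,j\}\in\sigma}\Big(\frac1{m_i}+\frac1{m_j}\Big)p^2\ell_n^{-2p}\rho_{ij}^{2p-2}\le2A .
$$
As $-\beta\kappa+2\beta^2=0$, the process
$$
\exp\Big(\beta\big(n-F(y(t))\big)+\beta^2\int_0^tA_s\,ds\Big)
$$
is a positive local supermartingale on $[0,\zeta)$. By (2.2), the quantity $n-F$ does not increase when atoms merge, and it is always non-negative. Now (3.4) follows from Fatou's lemma, the strong Markov property at $\zeta$, and induction on $n$. ∎

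### 3.3 Number of particles

**Proposition 3.2.** *There are $c,C>0$ such that, for every finitely supported $\nu$, every $t>0$ and every $x\ge C(1\vee t^{-d/(d+2)})$,*
$$
\mathbb P_\nu[N_t>x]\le2\exp\big(-c\,t\,x^{2+2/d}\big). \tag{3.5}
$$

*Proof.* If $k$ particles are matched, then $\sum_{i\text{ matched}}1/m_i\ge k^2$ by the Cauchy–Schwarz inequality. So Lemma 2.1(1) shows that, at almost every time when $N>n\ge n_0$,
$$
A\ge\frac p2\,\ell_N^{-2}\Big(\frac N2\Big)^2\ge c_1n^{2+2/d}.
$$
Let $T_n=\inf\{t:N_t\le n\}$ and $c_2=\beta^2c_1$. Applying (3.4) at time $T_{2n}$ gives
$$
\mathbb P_\nu[T_n-T_{2n}>s]\le\exp\big(2\beta n-c_2\,s\,n^{2+2/d}\big).
$$
Use this with $2^jn$ in place of $n$ and $s=2^{-j-1}t$. If $c_2tn^{1+2/d}\ge\max(8\beta,4)$, we obtain
$$
\mathbb P_\nu[T_n>t]\le\sum_{j\ge0}\exp\Big(2^{j+1}\beta n-\frac{c_2}2\,2^jt\,n^{2+2/d}\Big)\le2\exp\Big(-\frac{c_2}4\,t\,n^{2+2/d}\Big).
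$$
Take $n=\lfloor x\rfloor$. ∎

The constants do not depend on $\nu$. Conditioning at time $t/2$ therefore shows that (3.5) holds, with other constants, for every massive coalescing flow. Integrating it gives, for $t\le1$,
$$
\mathbb EN_t\le Ct^{-d/(d+2)},\qquad\mathbb E\int_0^tN_s\,ds\le Ct^{2/(d+2)}. \tag{3.6}
$$

## 4 Proof of the existence theorem

### 4.1 Weak attraction

Let $0\le\theta\le d-2$. We show that $\zeta=\infty$ almost surely.

On $\{\zeta<\infty\}$, some maximal set $J$ of $k\ge2$ particles has a common limit at time $\zeta$. Put $m_J=\sum_{i\in J}m_i$ and
$$
R=\frac1{m_J}\sum_{i<j,\ i,j\in J}m_im_j\rho_{ij}^2 .
$$
We work in the region where $R$ is small and the particles of $J$ are at distance at least $h>0$ from the others. Constants may depend on $h$ and on the masses.

For $i\in J$ we have $m_i^{-1}\nabla_iR=\nabla f(y_i)$, where $f=m_J^{-1}\sum_{l\in J}m_l\rho(\cdot,y_l)^2$. Near these particles, $\nabla^2f=2\,\mathrm{Id}+O(R)$. The contributions to $\mathcal LR$ are as follows.

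- The Laplacians give $d(k-1)+O(R)$.
- By (3.1), each matched pair inside $J$ gives $-\theta+O(R)$. There are at most $k-1$ such pairs.
- Each pair with exactly one end in $J$ gives $O(\sqrt R)$.

Since $d-\theta\ge2$, we get $\mathcal LR\ge2-C\sqrt R$. In normal coordinates one sees that the quadratic variation of $R$ has rate $4R+O(R^{3/2})$. Hence, for small $R$,
$$
\mathcal L\log R\ge-CR^{-1/2},\qquad\mathcal L\sqrt R\ge\tfrac14R^{-1/2}.
$$
So in this region $\log R+4C\sqrt R$ is a local submartingale bounded from above, and it cannot tend to $-\infty$. Taking a countable union over $J$, $h$ and rational starting times, we conclude that $\zeta=\infty$.

Consequently, along any massive coalescing flow, $N_t$ is finite and constant for $t>0$. Since $N$ is lower semicontinuous, $N(\mu)<\infty$. This proves the necessity in Theorem 1.2(i).

### 4.2 Construction of the flow

Let $\theta>d-2$ and $\mu\in\mathcal P$. Choose finitely supported $\nu^k\to\mu$.

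Under $\mathbb P_{\nu^k}$, the martingale (1.2) has a bounded rate of quadratic variation. By (3.2) and the monotonicity of $N$, the drift changes by at most $C_\varphi\int_0^hN_s\,ds$ over any time interval of length $h$. By (3.6) and the compactness of $\mathcal P$, the laws $\mathbb P_{\nu^k}$ are tight.

Let $\mathbb P$ be a limit point. It satisfies (E1). The set $\{N>x\}$ is open, so $\mathbb P$ also satisfies (3.5), and hence (E2).

To check (E3), let $G$ be a bounded continuous function of the path up to time $s>0$, and let $H$ be a bounded continuous function of the whole path. With $h(\nu)=\mathbb E_\nu H$, the Markov property reads
$$
\mathbb E_{\nu^k}[G\,H(\mu_{s+\cdot})]=\mathbb E_{\nu^k}[G\,h(\mu_s)]. \tag{4.1}
$$
By Proposition A.2, $h$ is continuous on the compact set $\mathcal P_n=\{N\le n\}$. It therefore agrees there with a continuous function on $\mathcal P$ bounded by $\|H\|_\infty$. By (3.5), the probability that $\mu_s\notin\mathcal P_n$ tends to zero as $n\to\infty$, uniformly in $k$ and under $\mathbb P$. So (4.1) passes to the limit. This proves (E3) and completes the proof of Theorem 1.2(i).

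For an arbitrary flow, the martingale problem (1.2) holds on $[s,\infty)$ for each $s>0$, by (E3). Using (3.2) and (3.6), we let $s\downarrow0$ and obtain Theorem 1.2(ii).

### 4.3 Sharpness of the rate

The upper bound in Theorem 1.2(iii) is (3.6). For the lower bound, suppose that $\mu\ge c\operatorname{vol}$ on some ball.

For small $r$, choose $k\asymp r^{-d}$ disjoint balls of radius $r$ inside that ball. Choose functions $\varphi_j\ge0$ supported in them such that
$$
\mu(\varphi_j)\ge cr^d,\qquad|\nabla\varphi_j|\le C/r,\qquad|\nabla^2\varphi_j|\le C/r^2.
$$
If $N_t\le k/2$, then at least half of the numbers $\mu_t(\varphi_j)$ vanish, so
$$
S:=\sum_j|\mu_t(\varphi_j)-\mu(\varphi_j)|\ge c'>0 .
$$

Applying (3.2) to $\sum_j\pm\varphi_j$ shows that $\sum_j|\Gamma(\nu)\varphi_j|\le Cr^{-2}N(\nu)$. The quadratic variations of the martingales (1.2) for the $\varphi_j$ sum to at most $Ctr^{-2}$. By (3.6) and the Cauchy–Schwarz inequality,
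$$
\mathbb ES\le Cr^{-2}t^{2/(d+2)}+C\big(t\,r^{-d-2}\big)^{1/2}.
$$
For $r=Lt^{1/(d+2)}$ with $L$ large, this is at most $c'/2$. Then $\mathbb P[N_t>k/2]\ge1/2$, which finishes the proof of Theorem 1.2. ∎

## 5 Large deviations

Fix a massive coalescing flow with $\theta>d-2$. Put $\mu^\varepsilon_t=\mu_{\varepsilon t}$ and $R_\varepsilon=\int_0^\varepsilon N_s\,ds$. We first show that the drift is invisible at speed $1/\varepsilon$.

**Lemma 5.1.** *For each $\delta>0$ there is $c_\delta>0$ such that, for small $\varepsilon$,*
$$
\mathbb P[R_\varepsilon>\delta]\le4\exp\big(-c_\delta\,\varepsilon^{-1-2/d}\big).
$$

*Proof.* Let $t_j=2^{-j-1}\varepsilon$ and $x_j=c_*\delta\,2^{-j/(d+2)}/t_j$ for $j\ge0$, where $c_*=1-2^{-1/(d+2)}$. Then $\sum_jt_jx_j=\delta$. By monotonicity, $R_\varepsilon\le\sum_jt_jN_{t_j}$. So $R_\varepsilon>\delta$ forces $N_{t_j}>x_j$ for some $j$.

Moreover,
$$
x_jt_j^{d/(d+2)}\ge c_*\delta\,\varepsilon^{-2/(d+2)},\qquad t_jx_j^{2+2/d}\ge(c_*\delta)^{2+2/d}\,2^j\,\varepsilon^{-1-2/d}.
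$$
For small $\varepsilon$, the first inequality allows us to apply (3.5) for all $j$. The second gives the claim after summation. ∎

Let $\mathcal S$ be the set of functions on $[0,1]\times M$ that are smooth, up to the endpoints, on each interval of some finite partition of $[0,1]$. As in Theorem 1.2(ii), Itô's formula associates with each $\varphi\in\mathcal S$ a continuous martingale $Z^\varphi$ starting at $0$, and
$$
\langle Z^\varphi,Z^\psi\rangle_t=\varepsilon\int_0^t\mu^\varepsilon_s(\nabla\varphi_s\cdot\nabla\psi_s)\,ds .
$$
If $\varphi$ is also continuous, then
$$
\sup_{t\le1}\Big|\mu_t^\varepsilon(\varphi_t)-\mu(\varphi_0)-\int_0^t\mu_s^\varepsilon(\partial_s\varphi_s)\,ds-Z_t^\varphi\Big|\le C_\varphi R_\varepsilon. \tag{5.1}
$$
The random variable
$$
\Lambda^\varphi=\exp\Big(\frac1\varepsilon Z_1^\varphi-\frac1{2\varepsilon}\int_0^1\mu^\varepsilon_s(|\nabla\varphi_s|^2)\,ds\Big)
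$$
has mean one and second moment at most $e^{C_\varphi/\varepsilon}$.

### 5.1 Upper bound

Let $f\in C^\infty(M)$, and let $\omega_h$ denote the modulus of continuity on $[0,1]$. The quadratic variation of $Z^f$ has rate at most $C\varepsilon$, so
$$
\mathbb P[\omega_h(Z^f)>\eta]\le Ch^{-1}e^{-c\eta^2/(\varepsilon h)} .
$$
Together with (5.1) and Lemma 5.1, this gives, for each $\eta>0$,
$$
\lim_{h\to0}\limsup_{\varepsilon\to0}\varepsilon\log\mathbb P[\omega_h(\mu^\varepsilon(f))>\eta]=-\infty .
$$
The space $\mathcal P$ is compact, and countably many such $f$ generate its topology. So $\mu^\varepsilon$ is exponentially tight along every sequence $\varepsilon\to0$ (see [8, Chapter 4]). It remains to prove the upper bound for compact sets of paths starting at $\mu$.

For smooth $\varphi$, consider the continuous functional
$$
J_\varphi(\gamma)=\gamma_1(\varphi_1)-\mu(\varphi_0)-\int_0^1\gamma_t\big(\partial_t\varphi_t+\tfrac12|\nabla\varphi_t|^2\big)\,dt .
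$$
By (5.1), $|J_\varphi(\mu^\varepsilon)-\varepsilon\log\Lambda^\varphi|\le C_\varphi R_\varepsilon$. Markov's inequality and Lemma 5.1 yield
$$
\limsup_{\varepsilon\to0}\varepsilon\log\mathbb P[J_\varphi(\mu^\varepsilon)>a]\le-a .
$$
Covering a compact set by finitely many open sets $\{J_\varphi>a\}$ gives the upper bound with rate $\sup_\varphi J_\varphi$.

Suppose that $\sup_\varphi J_\varphi(\gamma)=a<\infty$. By the Riesz theorem there is a vector field $v$ such that
$$
\partial_t\gamma+\operatorname{div}(v\gamma)=0\ \text{ weakly},\qquad\frac12\int_0^1\gamma_t(|v_t|^2)\,dt\le a.
$$
A weakly continuous solution of this equation is absolutely continuous for $W_2$, with $|\dot\gamma_t|^2\le\gamma_t(|v_t|^2)$ for almost every $t$; see [1, Theorem 8.3.1], and [6] for manifolds. Hence $I\le\sup_\varphi J_\varphi$, which proves the upper bound in Theorem 1.3.

The function $I$ is lower semicontinuous, and its level sets are compact by the Arzelà–Ascoli theorem.

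### 5.2 Lower bound

For $\varphi\in\mathcal S$, let $X_t$ be the flow of diffeomorphisms generated by $\nabla\varphi_t$. Put
$$
\gamma_t^\varphi=(X_t)_\#\mu,\qquad\mathcal A(\varphi)=\int_0^1\gamma^\varphi_t(|\nabla\varphi_t|^2)\,dt .
$$
Let $\widetilde{\mathbb P}=\Lambda^\varphi\,\mathbb P$. By the Cauchy–Schwarz inequality and Lemma 5.1, $R_\varepsilon\to0$ in $\widetilde{\mathbb P}$-probability. By Girsanov's theorem,
$$
\widetilde Z^\psi_t=Z^\psi_t-\int_0^t\mu_s^\varepsilon(\nabla\varphi_s\cdot\nabla\psi_s)\,ds
$$
is a $\widetilde{\mathbb P}$-martingale with quadratic variation $O(\varepsilon)$.

For $f\in C^\infty(M)$, take $\psi_t=f\circ X_t^{-1}$, which solves $\partial_t\psi+\nabla\varphi\cdot\nabla\psi=0$. Then (5.1) gives
$$
\sup_{t\le1}\big|\mu_t^\varepsilon(f\circ X_t^{-1})-\mu(f)\big|\to0\quad\text{in }\widetilde{\mathbb P}\text{-probability}.
$$
The maps $X_t$ are uniformly Lipschitz, so $\mu^\varepsilon\to\gamma^\varphi$ uniformly, in $\widetilde{\mathbb P}$-probability. In the same sense,
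$$
\varepsilon\log\Lambda^\varphi=\widetilde Z_1^\varphi+\frac12\int_0^1\mu_s^\varepsilon(|\nabla\varphi_s|^2)\,ds\to\frac12\mathcal A(\varphi).
$$
For an open set $O\ni\gamma^\varphi$, we have $\mathbb P[\mu^\varepsilon\in O]=\widetilde{\mathbb E}[1/\Lambda^\varphi;\ \mu^\varepsilon\in O]$. Therefore
$$
\liminf_{\varepsilon\to0}\varepsilon\log\mathbb P[\mu^\varepsilon\in O]\ge-\tfrac12\mathcal A(\varphi).
$$
The lower bound in Theorem 1.3 now follows from Lemma B.1. ∎

## Appendix A: Continuity in the initial condition

Here $\theta>d-2$, and constants may depend on $n$. By the definition of $A$ and Lemma 2.1(3), off the ties,
$$
\sum_i|b_i|+\sum_{i\text{ matched}}\frac1{m_i}+\operatorname{sep}^{p-2}\,\mathbb 1_{\{\operatorname{sep}<\ell_n\}}\le CA, \tag{A.1}
$$
with $C$ independent of the masses.

**Lemma A.1.** *If $\nu^k\to\nu$ and $N(\nu^k)=n>N(\nu)$, then $\mathbb P_{\nu^k}[\zeta>t]\to0$ for every $t>0$.*

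*Proof.* Passing to subsequences, we may assume that the masses $m^k$ and the positions $y^k$ converge. Either some mass tends to zero, or the limit $y^*$ of the positions lies outside $D_n$.

*Case 1: a mass tends to zero.* We may assume that particle $i$ is the lightest for all $k$, and that $m_i^k/m_l^k\to a_l\in[0,1]$ for each $l$. We may also assume that the occupation measures
$$
\pi_k(\cdot)=\mathbb E_{\nu^k}\int_0^{\zeta\wedge1}\mathbb 1_{\{y(t)\in\cdot\}}\,dt
$$
converge weakly on $M^n$ to some $\pi$. It suffices to show that $\pi=0$.

By (3.3) and (A.1), $\pi_k(\operatorname{sep}<\delta)\le C\delta^{2-p}$ for small $\delta$. So $\pi$ is carried by $D_n$.

Apply Itô's formula to $g\in C^\infty(M^n)$ and multiply by $m_i^k$. By (3.3) and (A.1), the drift terms vanish in the limit, and we obtain
$$
\int\sum_la_l\Delta_lg\,d\pi=0 .
$$
Since $a_i=1$, testing with products of Laplace eigenfunctions shows that $\pi$ is the product of the normalized volume in $y_i$ and a measure in the other variables.

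Fix $j\ne i$ and consider the open set
$$
U=\{\rho_{ij}<\ell_n,\ \rho_{ij}<\rho_{jl}\text{ for all }l\ne i,j\}.
$$
By Lemma 2.1(2), particle $i$ is matched on $U$, except at ties. So (3.3) and (A.1) give $\pi_k(U)\le Cm_i^k\to0$, and $\pi(U)=0$. But for almost all values of the other variables, the section of $U$ in $y_i$ is a nonempty ball. Hence $\pi=0$.

*Case 2: the masses are bounded below and $y^*\notin D_n$.* Constants may now depend on $y^*$ and on the lower bound for the masses. For $t\le1$, let
$$
S=\sup_{s\le t\wedge\zeta}\max_i\rho(y_i(s),y_i^*).
$$
We have $|b_i|\le CA^{1/(2-p)}$. By Hölder's inequality, (3.3) and $p\le1/4$,
$$
\mathbb E_{\nu^k}\int_0^{t\wedge\zeta}|b_i|\,ds\le Ct^{(1-p)/(2-p)}\le Ct^{2/5}.
$$
Embed $M$ in a Euclidean space and apply Doob's inequality to the coordinates. This gives $\limsup_k\mathbb E_{\nu^k}S\le Ct^{2/5}$. By (3.3), (2.3) and the continuity of $F$, also
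$$
\limsup_k\mathbb E_{\nu^k}\int_0^{t\wedge\zeta}A_s\,ds\le Ct^{2/5}.
$$

On the event $\{\zeta>t,\ S\le h\}$ we have $\operatorname{sep}\le2h$ throughout $[0,t]$. For small $h$, (A.1) then gives $\int_0^tA_s\,ds\ge c\,t\,h^{p-2}$. By Markov's inequality,
$$
\limsup_k\mathbb P_{\nu^k}[\zeta>t]\le C\big(t^{2/5}h^{-1}+t^{-3/5}h^{7/4}\big).
$$
With $h=t^{3/8}$, the right-hand side tends to zero as $t\to0$. The left-hand side is non-increasing in $t$, so it vanishes for every $t>0$. ∎

**Proposition A.2.** *For each $n$, the map $\nu\mapsto\mathbb P_\nu$ is weakly continuous on $\mathcal P_n=\{N\le n\}$.*

*Proof.* By (1.2) and (3.2), the laws $\mathbb P_\nu$, $\nu\in\mathcal P_n$, are tight. In particular, their paths have a common modulus of continuity in probability. Fix $T$, and let $\mathsf d$ be the Kantorovich distance between laws on $C([0,T],\mathcal P)$.

We use induction on $n$. For $n=1$ the process is a Brownian motion. Let $\nu^k\to\nu$. By the induction hypothesis, we may assume that $N(\nu^k)=n$.

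Suppose first that $N(\nu)<n$. By Lemma A.1, $\zeta\to0$ in probability, and hence $\mu_\zeta\to\nu$ in probability. Since $\mu_\zeta\in\mathcal P_{n-1}$, the strong Markov property and the induction hypothesis give $\mathbb P_{\nu^k}\to\mathbb P_\nu$.

So the map on $\mathcal P_n$ is continuous at every point of the compact set $\mathcal P_{n-1}$. Let $w(\varepsilon)$ be the supremum of $\mathsf d(\mathbb P_{\nu'},\mathbb P_{\nu''})$ over all $\nu',\nu''\in\mathcal P_n$ lying within $2\varepsilon$ of a common point of $\mathcal P_{n-1}$. Then $w(\varepsilon)\to0$ as $\varepsilon\to0$.

Now suppose that $N(\nu)=n$. Label the atoms so that masses and positions converge. Multiply the drift by a continuous cut-off equal to one on $\{\operatorname{sep}\ge\varepsilon\}$ and to zero near $\{\operatorname{sep}=0\}$. The resulting diffusions are tight, and their Girsanov densities with respect to independent Brownian motions are bounded in $L^2$. So every limit point spends zero time in the closed null set where the drift is discontinuous. It therefore solves the limiting martingale problem, which is well posed.

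Consequently, for all but countably many small $\varepsilon$, the time $\tau_\varepsilon\wedge T$ and the path stopped at that time converge jointly in law. At time $\tau_\varepsilon$, the state is within $\varepsilon$ of $\mathcal P_{n-1}$. Skorokhod's representation, the strong Markov property and the common modulus of continuity give
$$
\limsup_k\mathsf d(\mathbb P_{\nu^k},\mathbb P_\nu)\le w(\varepsilon).
$$
Let $\varepsilon\to0$. ∎

## Appendix B: Approximation of curves

**Lemma B.1.** *Let $d\ge2$, let $\mu$ have no atoms, and let $I(\gamma)<\infty$. Then there are $\varphi^k\in\mathcal S$ such that $\gamma^{\varphi^k}\to\gamma$ uniformly and $\limsup_k\mathcal A(\varphi^k)\le2I(\gamma)$.*

*Proof.* In Steps I–III we show that, for all $\nu\in\mathcal P$ and $\eta>0$, there is $\varphi\in\mathcal S$ with
$$
W_2(\gamma_1^\varphi,\nu)<\eta,\qquad\mathcal A(\varphi)<W_2(\mu,\nu)^2+\eta. \tag{B.1}
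$$

*Step I: discretization.* Let $r<r_0$ be small. By the Vitali–Besicovitch covering theorem, there are finitely many disjoint closed balls $B_j=\overline B(x_j,r_j)$, with $r_j\le r$ and $\mu(B_j)>0$, which carry mass at least $1-r$. Since $\mu$ has no atoms, $\max_j\mu(B_j)\to0$ as $r\to0$.

Let $\pi$ be an optimal coupling of $\mu$ and $\nu$. Choose points $z_j$ independently with laws $\pi(B_j\times\cdot)/\mu(B_j)$. For bounded $f_j$, the sum $\sum_j\mu(B_j)f_j(z_j)$ has variance $O(\max_j\mu(B_j))$. So the $z_j$ can be fixed in such a way that, as $r\to0$,
$$
\sum_j\mu(B_j)\delta_{z_j}\to\nu,\qquad\sum_j\mu(B_j)\rho(x_j,z_j)^2\le W_2(\mu,\nu)^2+o(1).
$$

*Step II: transport of the centres.* The diagonal of $M\times M$ has codimension $d\ge2$. By transversality, there are smooth curves $\xi_j:[0,1]\to M$ with the following properties:

- $\xi_j(0)=x_j$;
- $\xi_j$ is $r$-close in $C^1$ to a constant-speed minimizing geodesic from $x_j$ to $z_j$;
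- $\xi_j(t)\ne\xi_l(t)$ for all $t$ and $j\ne l$.

Let $\chi$ be a smooth cut-off equal to one near $0$ and to zero on $[1,\infty)$. For $h$ so small that the summands have disjoint supports, put
$$
\psi_t(x)=\sum_j\chi\big(\rho(x,\xi_j(t))/h\big)\,\big\langle\dot\xi_j(t),\exp_{\xi_j(t)}^{-1}x\big\rangle .
$$
Each $\xi_j$ is an integral curve of $\nabla\psi$. Moreover $|\nabla\psi|\le C_0$, with $C_0$ independent of $r$ and $h$.

*Step III: contraction of the balls.* Choose $r_j'\in(r_j,2r]$ so that the balls $B(x_j,r_j')$ are still disjoint. Choose smooth $\chi_j:[0,\infty)\to[0,1]$ equal to one on $[0,r_j]$ and to zero on $[r_j',\infty)$. For $\lambda\in(0,1)$, put $\lambda_t=1-(1-\lambda)t$ and
$$
\psi'_t(x)=\frac{1-\lambda}{\lambda_t}\sum_j\int_{\rho(x,x_j)}^\infty u\,\chi_j(u/\lambda_t)\,du .
$$
Then $|\nabla\psi'|\le2r$. At time one, the flow of $\nabla\psi'$ has contracted each $B_j$ towards its centre by the factor $\lambda$.

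Define $\varphi$ by running $\psi'$ during $[0,r]$ and $\psi$ during $[r,1]$, with speeds $1/r$ and $1/(1-r)$ respectively. The first stage costs at most $4r$. As $\lambda\to0$, the trajectories issued from $B_j$ converge to $\xi_j$ during the second stage. The remaining mass is at most $r$. Thus
$$
\limsup_{\lambda\to0}\mathcal A(\varphi)\le4r+\frac1{1-r}\Big(\sum_j\mu(B_j)\int_0^1|\dot\xi_j|^2\,dt+rC_0^2\Big).
$$
Taking $r$, and then $\lambda$, small proves (B.1).

*Step IV: concatenation.* Diffeomorphisms map non-atomic measures to non-atomic measures. So we may apply (B.1), rescaled in time, successively on the intervals $[(j-1)/k,j/k]$, each time from the current state towards $\gamma_{j/k}$. For $\eta$ small enough, the resulting $\varphi^k$ satisfies $W_2(\gamma^{\varphi^k}_{j/k},\gamma_{j/k})\le1/k$ for all $j$, and
$$
\mathcal A(\varphi^k)\le k\sum_{j=1}^kW_2(\gamma_{(j-1)/k},\gamma_{j/k})^2+\frac1k\le2I(\gamma)+\frac1k .
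$$
Bounded action makes the curves $\gamma^{\varphi^k}$ uniformly $\frac12$-Hölder continuous. Hence they converge uniformly to $\gamma$. ∎

## References

1. L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed., Birkhäuser, 2008.
2. R. Arratia, *Coalescing Brownian motions on the line*, PhD thesis, University of Wisconsin–Madison, 1979.
3. D. Dawson, J. Gärtner, Large deviations from the McKean–Vlasov limit for weakly interacting diffusions, *Stochastics* 20 (1987).
4. L. Dello Schiavo, The Dirichlet–Ferguson diffusion on the space of probability measures over a closed Riemannian manifold, *Ann. Probab.* 50 (2022).
5. L. Dello Schiavo, Massive particle systems, Wasserstein Brownian motions, and the Dean–Kawasaki equation, arXiv:2411.14936.
6. M. Erbar, The heat equation on manifolds as a gradient flow in the Wasserstein space, *Ann. Inst. H. Poincaré Probab. Statist.* 46 (2010).
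7. I. Fatkullin, A study of blow-ups in the Keller–Segel model of chemotaxis, *Nonlinearity* 26 (2013).
8. J. Feng, T. Kurtz, *Large Deviations for Stochastic Processes*, American Mathematical Society, 2006.
9. N. Fournier, B. Jourdain, Stochastic particle approximation of the Keller–Segel equation and two-dimensional generalization of Bessel processes, *Ann. Appl. Probab.* 27 (2017).
10. C. Kipnis, S. Olla, S. R. S. Varadhan, Hydrodynamics and large deviation for simple exclusion processes, *Comm. Pure Appl. Math.* 42 (1989).
11. V. Konarovskyi, A system of coalescing heavy diffusion particles on the real line, *Ann. Probab.* 45 (2017).
12. V. Konarovskyi, On asymptotic behavior of the modified Arratia flow, *Electron. J. Probab.* 22 (2017).
13. V. Konarovskyi, T. Lehmann, M.-K. von Renesse, Dean–Kawasaki dynamics: ill-posedness vs. triviality, *Electron. Commun. Probab.* 24 (2019).
14. V. Konarovskyi, V. Marx, On conditioning Brownian particles to coalesce, arXiv:2008.02568.
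15. V. Konarovskyi, M.-K. von Renesse, Modified massive Arratia flow and Wasserstein diffusion, *Comm. Pure Appl. Math.* 72 (2019).
16. V. Konarovskyi, M.-K. von Renesse, Reversible coalescing-fragmentating Wasserstein dynamics on the real line, arXiv:1709.02839.
17. A. Pratelli, On the equality between Monge's infimum and Kantorovich's minimum in optimal mass transportation, *Ann. Inst. H. Poincaré Probab. Statist.* 43 (2007).
18. M.-K. von Renesse, K.-T. Sturm, Entropic measure and Wasserstein diffusion, *Ann. Probab.* 37 (2009).
19. K.-T. Sturm, Wasserstein diffusion on multidimensional spaces, arXiv:2401.12721.
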